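\documentclass[10pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathfrak e}
\newcommand{\cm}{\underline c}
\newcommand{\dm}{\underline\delta}
\newcommand{\dd}{\,{\rm d}}

\title[A folk theorem for the degenerate Nash system]{Global Existence and a Folk Theorem for Classical Solutions of the Degenerate Nash System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Nash system of a deterministic differential game with $N\ge3$ players and general non-separable, uniformly convex Hamiltonians. We prove that a $C^1$ vector of cost functions with the given final data and non-vanishing externalities is a uniform limit of global classical solutions if and only if it satisfies a pointwise feasibility inequality. This yields existence on every time horizon and in every dimension, without monotonicity, and it shows that uniqueness fails. For mean field games with non-vanishing externalities it settles the convergence problem for classical solutions without noise: some solutions converge to the solution of the master equation, while the equilibria of others follow any prescribed Lipschitz flow. The regularity cannot be raised to $C^{1,\gamma}$ with $\gamma>1/2$, even for displacement monotone $C^2$ data.
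\end{abstract}

\maketitle

\section{Introduction}

The master equation of a mean field game (MFG) is the formal limit of the Nash system, which describes closed-loop equilibria of the $N$-player game. With non-degenerate idiosyncratic noise the Nash system is parabolic, and a classical solution of the master equation forces its solutions to converge \cite{CDLL}. See \cite{Lac} for a compactness approach, and \cite{CJR} for noise that vanishes slowly as $N\to\infty$.

Without idiosyncratic noise, the limit problem is well understood for displacement monotone data. Following \cite{GM,GMMZ}, Bansil, M\'esz\'aros and Mou \cite{BMM} proved that the master equation then has a unique global classical solution. They pointed out that the well-posedness of the corresponding Nash system is open, and suggested that their theorem could lead to a convergence result. For deterministic games the question was raised again in \cite{LM}. Convergence is known for open-loop equilibria \cite{FS,LM}.

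The deterministic Nash system is an old source of difficulty. With a one-dimensional state there are existence results in particular regimes \cite{CP,BS1}. In higher dimension the system is generically not hyperbolic \cite{BS2,Bre}, so the usual Cauchy theory does not apply. Equilibria are therefore usually built from strategies that are discontinuous, have memory or use an auxiliary guide, and in such classes one has folk theorems \cite{Kon,THL,BCR,Ave}; see also \cite{JW}. Closest to our work is that of Averboukh \cite{Ave}. He constructs equilibria with a guide from cost functions that satisfy viability conditions, and observes that such functions need not solve the Nash system. We show that, up to a uniformly small error, the folk theorem already holds for classical solutions of the system.

We consider
\begin{equation}\label{eq:nash}
\left\{
\begin{array}{ll}
-\pa_tv^i+H^i(x,D_iv^i)+\sum_{j\ne i}\pa_pH^j(x,D_jv^j)\cdot D_jv^i=0&\text{in }Q:=[0,T]\times\R^{n},\\[3pt]
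v^i(T,\cdot)=G^i&\text{in }\R^n,
\end{array}\right.
\end{equation}
for $i=1,\dots,N$. Here $n=dN$, $x=(x_1,\dots,x_N)\in(\R^d)^N$, and $D_j$ is the gradient in $x_j$.

\begin{defin}
A \emph{classical solution} is a function $v\in C^1(Q;\R^N)$ that satisfies \eqref{eq:nash} at every point. Its \emph{feedback} is $\alpha=(\alpha_1,\dots,\alpha_N)$, where $\alpha_i=-\pa_pH^i(x,D_iv^i)$.
\end{defin}

{\bf The description of our results.} Let $N\ge3$ and let $L^i$ be the Lagrangian of player $i$. Call $w\in C^1(Q;\R^N)$ \emph{non-degenerate} if the positions of three fixed players matter to everybody else:
\begin{equation}\label{eq:nd}
D_jw^i\ne0\ \text{ in }Q,\qquad\text{for } j\in\{1,2,3\}\text{ and }i\ne j.
\end{equation}
Our main result (Theorem \ref{thm:main}) says that a non-degenerate $w$ with $w(T,\cdot)=G$ is a uniform limit of classical solutions \emph{if and only if}
\begin{equation}\label{eq:feas}
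\forall (t,x)\in Q\quad\exists a\in\R^n:\qquad \pa_tw^i+a\cdot Dw^i+L^i(x,a_i)\le0\quad\text{for all }i.
\end{equation}
This condition only asks that the players could achieve the costs $w$ by cooperating. It contains no incentive constraint. Moreover, the equilibrium trajectories can be made to follow any continuous selection $a(t,x)$ in \eqref{eq:feas}. We obtain the following answers to the questions of \cite{BMM}.

\begin{enumerate}
\item \emph{Existence holds and uniqueness fails.} If the final costs satisfy \eqref{eq:nd} and $L^i(x,0)$ is bounded above by a $C^1$ function of $x_i$, there are infinitely many classical solutions for every $T$ (Corollary \ref{cor:exist}).
\item \emph{The master equation does not determine the limit.} If its solution $V$ satisfies $\pa_\mu V\neq0$, some classical solutions of \eqref{eq:nash} converge to $V$. Others have equilibria that follow the flow of an arbitrary bounded Lipschitz vector field (Corollary \ref{cor:mfg}). In Example \ref{ex:social} they approach the social optimum.
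\item \emph{Much smoother solutions need not exist.} For some data that satisfy all the assumptions of \cite{BMM}, classical solutions exist but none is $C^{1,\gamma}$ with $\gamma>1/2$ (Proposition \ref{prop:reg}).
\end{enumerate}
Common noise is not treated here. Remark \ref{rmk:scope} lists the other limits of these results.

The proof is by convex integration. From Nash and Kuiper \cite{Nas,Kui} (see also \cite{Gro}) we take the gradual removal of a strict inequality by fast oscillations, and the corrugation in Lemma \ref{lem:corr}. Waves that move with a locally frozen velocity are used as in \cite{DLS}. The new ingredients are an oscillation that transfers an incentive defect from one player to the others, and a procedure that brings these transfers to an end. Proposition \ref{prop:reg} is an elementary instance of the microlocal obstruction studied by M\'etivier \cite{Met}.

Section \ref{sec:2} contains the setup. Section \ref{sec:3} constructs the oscillations and Section \ref{sec:4} iterates them. The main theorem and its consequences are proved in Section \ref{sec:5}.

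\section{Notations, setup and assumptions}\label{sec:2}

\subsection{Standing assumptions}
We fix $T>0$, $d\ge1$ and, unless stated otherwise, $N\ge3$.

\begin{assum}\label{as}
For each $i$ we have $G^i\in C^2(\R^n)$ and $H^i\in C^2(\R^n\times\R^d)$. There is $\Lambda\ge1$ such that $\Lambda^{-1}{\rm Id}\le\pa_{pp}H^i\le\Lambda\,{\rm Id}$ and $\pa_{pp}H^i$ is $\Lambda$-Lipschitz in $p$.
\end{assum}

The letter $C$ denotes constants that depend only on $N,d,\Lambda$. Set $L^i(x,a):=\sup_p\{-a\cdot p-H^i(x,p)\}$. Then $L^i$ is $C^2$, $\Lambda^{-1}{\rm Id}\le\pa_{aa}L^i\le\Lambda\,{\rm Id}$, and $\pa_{aa}L^i$ is $C$-Lipschitz in $a$. We have $p+\pa_aL^i(x,a)=0$ exactly when $a=-\pa_pH^i(x,p)$, and in that case $a\cdot p+L^i=-H^i$. We often omit the argument $x$ of $L^i$.

\subsection{Subsolutions and equilibria}
A \emph{pair} $(v,\alpha)$ consists of a $C^1$ function $v$ with values in $\R^N$ and a continuous function $\alpha$ with values in $\R^n$. We define the \emph{slack}, the \emph{defect} and the \emph{exposure} of player $i$ by
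\begin{equation}\label{eq:cI}
c_i:=-\big(\pa_tv^i+\alpha\cdot Dv^i+L^i(\alpha_i)\big),\qquad I_i:=D_iv^i+\pa_aL^i(\alpha_i),\qquad\rho_i:=\Big(\sum_{j\ne i}|D_jv^i|^2\Big)^{1/2}.
\end{equation}
Thus $v$ solves the equations in \eqref{eq:nash}, with feedback $\alpha$, if and only if $c=0$ and $I=0$.

\begin{defin}
A \emph{subsolution} is a pair $(w,\bar\alpha)$ on $Q$ with $w(T,\cdot)=G$ and $c_i\ge0$ for all $i$. It is \emph{non-degenerate} if \eqref{eq:nd} holds. It is \emph{uniform} if $c,I,\rho$ are bounded and the vectors in \eqref{eq:nd} are bounded away from zero.
\end{defin}

We recall the standard verification argument.

\begin{lem}\label{lem:verif}
Let $v$ be a classical solution with feedback $\alpha$. Let $X:[t_0,T]\to\R^n$ be absolutely continuous, with $\dot X^i\in L^2$ and $\dot X^j=\alpha_j(t,X)$ for $j\ne i$. Then
\[
\int_{t_0}^TL^i(X_t,\dot X^i_t)\dd t+G^i(X_T)\ge v^i(t_0,X_{t_0}),
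\]
with equality if $\dot X^i=\alpha_i(t,X)$.
\end{lem}
\begin{proof}
Since $\alpha_i$ minimizes $a\mapsto a\cdot D_iv^i+L^i(a)$, we have $\frac{\rm d}{{\rm d}t}v^i(t,X_t)+L^i(X_t,\dot X^i_t)\ge-c_i=0$, with equality when $\dot X^i=\alpha_i$.
\end{proof}

Hence $\alpha$ is a Markov perfect equilibrium. A continuous feedback may have several trajectories, but the lemma applies to all of them. If $\alpha$ has linear growth, trajectories exist up to time $T$ under every deviation.

\subsection{The roadmap of the proof}
We start from a subsolution and remove its slack and its defects by adding fast oscillations. The defect of player $k$ can be removed if other players, whom we call punishers, react to the position of $k$. The punishers then acquire defects of order $|I_k|^2/\rho_k$. When slack and defects are small compared with the exposures, this leads to a convergent iteration (Proposition \ref{prop:iter}).

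Large defects could be passed around forever. To prevent this we arrange that, at each point, player 1 or player 2 has a very large exposure. We move all defects to that player, who can then be disciplined by negligible reactions (Proposition \ref{prop:big}).

\section{Oscillatory perturbations}\label{sec:3}

In this section and the next we work on $\Omega:=[0,T)\times\R^n$, with points $y=(t,x)$. To keep track of trajectories we add to a pair a function $u\in C^1(\Omega;\R^n)$ and set $g:=\pa_tu+(Du)\alpha$. We call $(v,\alpha,u)$ a \emph{state}. The quantities of a modified state carry a prime. We write $\T=\R/\mathbb Z$, and $\langle\cdot\rangle$ for the mean over $\T$.

\subsection{Waves}

\begin{lem}\label{lem:osc}
Let $(\tau,\xi)\in\R\times\R^n$. Let $a:\Omega\times\T\to\R^n$ and $r=(r_1,\dots,r_N,r_u):\Omega\times\T\to\R^N\times\R^n$ be continuous and zero for $y$ outside a compact set, with $\langle r\rangle=0$. Then there is a state, unchanged outside any given neighborhood of this set, such that at each $y$, for some $\theta\in\T$ and up to arbitrarily small uniform errors,
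\[
(v',u')=(v,u),\qquad\alpha'=\alpha+a(y,\theta),\qquad(\pa_t,D)(v',u')=(\pa_t,D)(v,u)+r(y,\theta)\otimes(\tau,\xi).
\]
In particular, with $m:=\tau+(\alpha+a)\cdot\xi$ and up to such errors,
\begin{equation}\label{eq:newc}
c_i'=c_i-a\cdot Dv^i-L^i(\alpha_i+a_i)+L^i(\alpha_i)-r_im,\qquad g'=g+(Du)a+r_um.
\end{equation}
\end{lem}
\begin{proof}
Approximate $r$ uniformly by a smooth $\tilde r$ with zero mean and with compact support in the given neighborhood. Put $\theta=\lambda(\tau t+\xi\cdot x)$, $\alpha'=\alpha+a(y,\theta)$ and $(v',u')=(v,u)+\lambda^{-1}\int_0^\theta\tilde r(y,\cdot)$. The primitive is periodic in $\theta$, so it suffices to take $\lambda$ large.
\end{proof}

\noindent{\bf Convention.} The remaining statements of Sections \ref{sec:3} and \ref{sec:4} are to be read as follows. \emph{For every continuous $\err:\Omega\to(0,\infty)$, the new state can be chosen so that $|v'-v|,|u'-u|,|g'-g|\le\err$, and so that the asserted estimates hold at each point up to an additive error $\err$.}

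All our estimates are pointwise in $y$ and depend continuously on the values of $\alpha,Dv,Du,c$ at $y$. We may therefore compose a locally finite sequence of modifications, taking the errors small and summable. We do not display these errors.

A \emph{system of patches} is a locally finite cover $(O_j)$ of $\Omega$ by relatively compact open subsets, with at most $n+2$ of them containing any point. It comes with points $y_j\in O_j$ and a partition of unity $\psi_j\in C_c(O_j)$. Every open cover has such a refinement, because $\Omega$ has covering dimension $n+1$. A modification attached to $O_j$ is always supported in $O_j$.

\begin{lem}\label{lem:wave}
Let $(\tau,\xi)$ and $a$ be as above, with $\langle a\rangle=0$. Suppose that $\tilde\sigma:=\tau+\alpha\cdot\xi>0$ and $|a\cdot\xi|\le\tilde\sigma/2$ on the compact set. Define $m=\tilde\sigma+a\cdot\xi$ and
\begin{equation}\label{eq:r}
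b_i=\langle L^i(\alpha_i+a_i)\rangle-L^i(\alpha_i),\qquad
r_i=-\frac{a\cdot Dv^i+L^i(\alpha_i+a_i)-L^i(\alpha_i)-b_i}{m},\qquad r_u=-\frac{(Du)a}{m},
\end{equation}
with $r=0$ outside that set. Then there is a state such that at each $y$, for some $\theta$,
\[
c'=c-b,\qquad\alpha'=\alpha+a(y,\theta),\qquad D(v',u')=D(v,u)+r(y,\theta)\otimes\xi .
\]
\end{lem}
\begin{proof}
The map $\theta\mapsto\tilde\theta=\theta+\tilde\sigma^{-1}\int_0^\theta a\cdot\xi$ is a homeomorphism of $\T$ that depends continuously on $y$, and ${\rm d}\tilde\theta=m\dd\theta/\tilde\sigma$. Since $\langle rm\rangle=0$, the function $r$ has zero mean in the variable $\tilde\theta$. Apply Lemma \ref{lem:osc} in this variable and use \eqref{eq:newc}.
\end{proof}

Note that $\frac1{2\Lambda}\langle|a_i|^2\rangle\le b_i\le\frac\Lambda2\langle|a_i|^2\rangle$.

\subsection{Lowering the slack and raising the exposure}

\begin{lem}\label{lem:burn}
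For every continuous $B:\Omega\to[0,\infty)^N$ there is a state with $c'=c-B$, $Dv'=Dv$ and $|\alpha_i'-\alpha_i|+|I_i'-I_i|\le C\sqrt{B_i}$.
\end{lem}
\begin{proof}
Take a system of patches and a unit vector $e\in\R^d$. For each $j$ in turn, apply Lemma \ref{lem:wave} with $(\tau,\xi)=(1,0)$ and $a_i=A_ie\cos2\pi\theta$. The quantity $b_i$ is strictly increasing in $A_i\ge0$ and comparable to $A_i^2$. So the equation $b_i=\psi_jB_i$ defines a continuous function $A_i\le C\sqrt{B_i}$.
\end{proof}

\begin{lem}\label{lem:corr}
Suppose that $D_3v^1\ne0$ in $\Omega$, and let $M_0:\Omega\to[0,\infty)$ be continuous. There is a state with
\[
|D_3v'^1|^2+|D_3v'^2|^2\ge M_0^2,
\]
in which $\alpha,c,I$ and all other blocks $D_jv^i$ are unchanged. Where $M_0=0$, all of $Dv$ is unchanged.
\end{lem}
\begin{proof}
Let $J_0$ be the Bessel function. For $\kappa\ge1$ let $f(\kappa)$ be the smallest non-negative solution of $J_0(f)=1/\kappa$, and let $\gamma_\kappa(\theta)=\kappa\exp(\mathrm if(\kappa)\cos2\pi\theta)$. These are Kuiper's loops. They depend continuously on $\kappa$ and satisfy $\gamma_1\equiv1$, $\langle\gamma_\kappa\rangle=1$ and $|\gamma_\kappa|=\kappa$.

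Choose patches so small that two conditions hold on each $\overline{O_j}$. First, $M_0|\alpha-\alpha(y_j)|\le\err/(4n+8)$. Second, $z:=\xi\cdot Dv^1+\mathrm i\,\xi\cdot Dv^2\neq0$ for some coordinate vector $\xi=\xi^{(j)}$ of the variable $x_3$. For each $j$ in turn, apply Lemma \ref{lem:osc} with $a=0$, $\tau=-\alpha(y_j)\cdot\xi$ and
\[
r_1+\mathrm ir_2=(\gamma_\kappa-1)z,\qquad\kappa=1+\min\{1,(n+2)\psi_j\}\,(M_0/|z|-1)_+ .
\]
Here $z$ has its current value, and the other components of $r$ are zero.

This step replaces $z$ by $\gamma_\kappa z$ and changes no other spatial derivative. Hence none of the moduli $|z|$ ever decreases. Every point has an index $j$ with $(n+2)\psi_j\ge1$, and after that step $|z|\ge M_0$ there. Finally $|r|\le2M_0$, so by \eqref{eq:newc} each step changes $c$ by at most $2M_0|\alpha-\alpha(y_j)|$. The total is at most $\err/2$.
\end{proof}

\subsection{Transferring a defect}
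The next lemma is the main mechanism. In a wave the actions have zero mean in time along trajectories, while the gradients have zero mean in space. A trajectory crosses the wave at a speed $m$ that depends on the action, so the two means differ. Their difference shifts the defect.

\begin{lem}\label{lem:step}
There is $\eta=\eta(N,d,\Lambda)\in(0,1)$ with the following property. Fix a player $k$. Let $\sigma:\Omega\to(0,1]$, $B:\Omega\to[0,\infty)$, $J:\Omega\to\R^d$ and $\nu:\Omega\to\R^n$ be continuous, with
\[
d\sigma|J|\le B\le\eta^2\sigma^2,\qquad\nu_k=0,\qquad\nu\cdot Dv^k>1\ \text{ on }\operatorname{supp}B.
\]
Put $p_i=\sqrt B(\sigma+|I_k|)|\nu_i|$. Then there is a state such that, for all $i\ne k$:
\begin{enumerate}
\item[(a)] $|I_k'-I_k-J|\le CB$, \ $|c_k'-c_k+B|\le B/10$, \ and \ $|\alpha_k'-\alpha_k|+|D_kv'^k-D_kv^k|\le C\sqrt B$;
\item[(b)] $|I_i'-I_i|+|\alpha_i'-\alpha_i|\le Cp_i$ \ and \ $|c_i'-c_i|\le Cp_i^2$;
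\item[(c)] $D_jv'=D_jv$ for $j\ne k$, and
\[
|D_kv'^i-D_kv^i|\le\frac C\sigma\Big(\sqrt B\,|D_kv^i|+\sum_{l\ne i}p_l|D_lv^i|+(|I_i|+p_i)p_i\Big);
\]
\item[(d)] $|Du'-Du|\le C\sigma^{-1}\big(\sqrt B+\sum_lp_l\big)|Du|$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose patches with $|\sigma-\sigma(y_j)|+|\alpha_k-\alpha_k(y_j)|\le\sigma/40$ on $O_j$. We apply one wave for each $j$ and each of the $2d$ vectors $e\in\{\pm e_1,\dots,\pm e_d\}$. At most $C$ waves act at any point. Let $\xi\in\R^n$ have $k$-th block $e$ and all other blocks zero. Using the initial state, set
\[
\tau=\sigma(y_j)-\alpha_k(y_j)\cdot e,\qquad z=\psi_j\Big(\frac B{d\sigma}+\frac{J\cdot e}2\Big).
\]
Then $z\ge0$ and, summing over all waves,
\begin{equation}\label{eq:sumz}
\sum z=2B/\sigma,\qquad\sum z\,e=J.
\end{equation}

All other quantities are evaluated in the current state. We will see that each wave changes $\alpha_k$ and $I_k$ by at most $C\sqrt B\le C\eta\sigma$. For small $\eta$ we may therefore assume inductively that $|\tilde\sigma-\sigma|\le\sigma/20$ on $O_j$. Define
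\[
q=\pa_{aa}L^k(\alpha_k)^{-1}e,\qquad A=\Big(\frac{2z\tilde\sigma}{q\cdot e}\Big)^{1/2}\le C\sqrt B,\qquad a_k=Aq\cos2\pi\theta,\qquad\varrho=z-A\cos2\pi\theta.
\]
Whatever the other blocks of $a$ are, we have $m=\tilde\sigma+a_k\cdot e\in[\tilde\sigma/2,3\tilde\sigma/2]$ and $\langle\varrho m\rangle=z\tilde\sigma-A^2(q\cdot e)/2=0$. Hence
\[
P:=-\big(a_k\cdot D_kv^k+L^k(\alpha_k+a_k)-L^k(\alpha_k)-b_k\big)-\varrho m
\]
has zero mean. The bracket equals $I_k\cdot a_k+O(A^2)$, and $z\le CA$. Therefore $|P|\le CA(\sigma+|I_k|)$. The punishers play
\[
a_i=\frac{P\,\nu_i}{\max\{1,\nu\cdot Dv^k\}},\qquad i\ne k.
\]
Then $\langle a\rangle=0$ and $\sum_{i\ne k}a_i\cdot D_iv^k=P$. So Lemma \ref{lem:wave} applies, and \eqref{eq:r} gives $r_k=\varrho$.

Only derivatives in $x_k$ change. In particular $\nu\cdot Dv^k$ is preserved. By Taylor's formula, for every $\theta$,
\[
I_k'-I_k=\varrho e+\pa_aL^k(\alpha_k+a_k)-\pa_aL^k(\alpha_k)=ze+O(A^2),\qquad b_k=\frac{A^2(q\cdot e)}4+O(A^3)=\frac{z\tilde\sigma}2+O(A^3).
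\]
Summing with \eqref{eq:sumz} gives (a) if $\eta$ is small. For $i\ne k$ we have $|a_i|\le Cp_i$, which gives (b). Finally,
\[
a_i\cdot D_iv^i+L^i(\alpha_i+a_i)-L^i(\alpha_i)-b_i=I_i\cdot a_i+O(p_i^2).
\]
So \eqref{eq:r} gives (c) and (d) for a single wave. They persist after $C$ waves, because $\sqrt B\le\sigma$ and the derivatives in $x_l$, $l\ne k$, do not change.
\end{proof}

We decrease $\eta$ so that $C\eta\le1/2$ for the constant in (c). Repeating Lemma \ref{lem:step} removes a large defect at a small cost in slack.

\begin{lem}\label{lem:transfer}
Fix $k$. Let $S,h:\Omega\to(0,\infty)$, $\vartheta:\Omega\to(0,1]$ and $\nu:\Omega\to\R^n$ be continuous, with
\[
|I_k|\le S,\qquad0<c_k\le\min\{1,S^2\},\qquad\nu_k=0,\qquad\nu\cdot Dv^k>1\ \text{ on }\{|I_k|\ge h\}.
\]
Then there is a state such that, for all $i\ne k$:
\begin{enumerate}
\item[(a)] $|I_k'|\le\min\{h,S\}+C\vartheta c_k$, \ $|c_k'-c_k|\le C\vartheta c_k$, \ and \ $|\alpha_k'-\alpha_k|\le CS$;
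\item[(b)] $|I_i'-I_i|+|\alpha_i'-\alpha_i|\le CS^2|\nu_i|$ \ and \ $|c_i'-c_i|\le C\vartheta c_kS^2|\nu_i|^2$;
\item[(c)] $D_jv'=D_jv$ for $j\ne k$, and
\[
|D_kv'^i|\ge e^{-CS^2/(\vartheta c_k)}|D_kv^i|-CS\Big(\sum_{l\ne i}|\nu_l||D_lv^i|+|\nu_i|\big(|I_i|+S^2|\nu_i|\big)\Big);
\]
\item[(d)] $\alpha,c,Dv$ are unchanged at the points where $|I_k|\le h$.
\end{enumerate}
\end{lem}
\begin{proof}
Using the initial state, put $\sigma=\vartheta c_k/S\le\min\{1,S\}$ and $J=-(1-h/|I_k|)_+I_k$. Split $J=\sum_{q\ge0}J_q$ into continuous pieces with the direction of $J$ and lengths
\[
|J_q|=\min\{\ell,(|J|-q\ell)_+\},\qquad\ell=\eta^2\sigma/d.
\]
At most $CS/\sigma$ pieces are non-zero at any point. Apply Lemma \ref{lem:step} successively with $J_q$ and $B_q=d\sigma|J_q|\le\eta^2\sigma^2$. Then
\[
\sum_qB_q\le d\vartheta c_k,\qquad\sum_q\sqrt{B_q}\le CS.
\]
Consequently $|I_k|\le CS$ throughout, and $p_i\le C\sqrt{B_q}\,S|\nu_i|$. Summation gives (a) and (b). Each step with $B_q\ne0$ yields $|D_kv'^i|\ge\frac12|D_kv^i|-E$, where $E$ has the form of the subtracted term in (c). Iterating at most $CS/\sigma$ times gives (c). Part (d) holds because all $B_q$ vanish at these points.
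\end{proof}

\section{From subsolutions to exact solutions}\label{sec:4}

\subsection{The iteration}

\begin{prop}\label{prop:iter}
There is $\eps_0=\eps_0(N,d,\Lambda)\in(0,10^{-3})$ with the following property. Suppose that a state satisfies, in $\Omega$ and for all $i,k$,
\begin{equation}\label{eq:good}
0<c_k\le\eps_0,\qquad|I_k|\le c_k^{2/3},\qquad c_k^{5/6}\le\eps_0\,\rho_k\,c_i^{2/3}.
\end{equation}
Then there is a state with $c'=0$ and $I'=0$ exactly, such that, with $\bar c=\max_kc_k$,
\begin{equation}\label{eq:close}
|\alpha'-\alpha|\le C\bar c^{\,1/6},\qquad|Dv'-Dv|\le C\bar c^{\,1/6}(1+|Dv|).
\end{equation}
\end{prop}
\begin{proof}
Denote the initial slack and exposure by $c^0$ and $\rho^0$. In stage $q=0,1,\dots$ write $\ell_k=2^{-q}c_k^0$. We show by induction that at the start of each stage
\begin{equation}\label{eq:ind}
|c_k-\ell_k|\le\ell_k/4,\qquad|I_k|\le\ell_k^{2/3},
\end{equation}
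and that during each stage $|I_k|\le2\ell_k^{2/3}$ and $\rho_k^0/2\le\rho_k\le2\rho_k^0$.

In stage $q$ we apply Lemma \ref{lem:step} for $k=1,\dots,N$ in turn, with
\[
J=-I_k,\qquad B=c_k-\ell_k/2,\qquad\sigma=\frac{\ell_k^{1/3}}{10d},\qquad\nu_i=\frac{2D_iv^k}{\rho_k^2}\quad(i\ne k).
\]
As long as $\ell_k/5\le B\le\ell_k$ and $|I_k|\le2\ell_k^{2/3}$, the hypotheses of that lemma hold for small $\eps_0$. By \eqref{eq:good}, and since $5/6>2/3$,
\begin{equation}\label{eq:p}
p_i\le C\ell_k^{5/6}/\rho_k^0\le C\eps_0\min_j\ell_j^{2/3}.
\end{equation}
Hence, within one stage, the turns of the other players change $I_k$ by at most $C\eps_0\ell_k^{2/3}$ and $c_k$ by at most $C\eps_0\ell_k$. This gives the required bounds on $B$ and $I_k$ when the turn of $k$ comes. That turn leaves $|I_k|\le C\ell_k$ and $|c_k-\ell_k/2|\le\ell_k/10$. For small $\eps_0$ we obtain \eqref{eq:ind} for stage $q+1$, with strict inequalities.

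Taking $i=k$ in \eqref{eq:good} shows that $(c_i^0)^{1/6}\le\rho_i^0$, so $\ell_i^{2/3}\le2\rho_i$. By \eqref{eq:p} and Lemma \ref{lem:step}, the turn of $k$ therefore changes
\begin{itemize}
\item $(D_jv^i)_{j\ne i}$ by at most $C\ell_k^{1/6}\rho_i$, for every $i$;
\item $Du$ by at most $C\ell_k^{1/6}|Du|$;
\item $\alpha$ and $D_kv^k$ by at most $C\ell_k^{1/2}$.
\end{itemize}
The sum of $\ell_k^{1/6}$ over all turns is at most $C\bar c^{\,1/6}\le C\eps_0^{1/6}$. This proves the bounds on $\rho$ and closes the induction. The errors of the Convention are chosen summable, and so small that the strict inequalities persist.

Thus $v,u,g,\alpha,Dv,Du$ converge locally uniformly, while $c\to0$ and $I\to0$. By \eqref{eq:cI} and the definition of $g$, the time derivatives of $v$ and $u$ converge as well. The limit is a state with $c=0$ and $I=0$, and it satisfies \eqref{eq:close}.
\end{proof}

\subsection{Removing large defects}

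\begin{prop}\label{prop:big}
Let $(v,\alpha,u)$ be a state such that $(v,\alpha)$ is the restriction of a subsolution with $\cm:=\min_ic_i>0$ in $\Omega$, $c=0$ on $\{t=T\}$, and $I=0$ in a neighborhood of $\{t=T\}$. Let $R:Q\to[1,\infty)$ be continuous and such that, in $\Omega$,
\begin{equation}\label{eq:R}
c_i\le R,\qquad c_i+|I_i|^2\le R\cm,\qquad|D_jv^i|\ge1/R\quad(j\le3,\ j\ne i).
\end{equation}
Then there is a state that satisfies \eqref{eq:good} exactly, and in which $\alpha,c,Dv$ are unchanged in a neighborhood of $\{t=T\}$. Moreover $|\alpha'-\alpha|\le K(R)$ for a function $K$ that depends only on $N,d,\Lambda$.
\end{prop}
\begin{proof}
We write $c^0$ for the initial slack, and $\cm$ always refers to $c^0$. The letter $K$ denotes continuous non-decreasing functions of $R(y)$, with $K\geq1$, which depend only on $N,d,\Lambda$. We use four continuous parameters, fixed in this order:
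\begin{itemize}
\item a small $\vartheta=\vartheta(R)>0$;
\item a small $\delta=\delta(R)\in(0,\eps_0/4]$, and we set $\dm:=\min\{\cm,\delta\}$;
\item a large $M=M(R,\dm)\ge1$;
\item a function $M_0\ge0$.
\end{itemize}
No function $K$ will depend on $\delta$, $M$ or $M_0$.

Let $F$ be the closure of the set where, initially, $\max_ic_i>\delta/2$ or $I\ne0$. It is disjoint from a neighborhood of $\{t=T\}$. To \emph{cap} $c_k$ at a function $\kappa_k$ means to replace it by $\min\{c_k,\kappa_k\}$, using Lemma \ref{lem:burn}. A \emph{transfer} is an application of Lemma \ref{lem:transfer} with our $\vartheta$ and with $S=K\sqrt{\cm}$ for a suitable $K$. Blocks of $\nu$ that are not listed are zero.

\smallskip
{\it Step 1: players $3,\dots,N$.} Apply Lemma \ref{lem:corr} with $M_0$. Then, for $k=3,\dots,N$, cap $c_k$ at $\kappa_k=\delta$ and make a transfer with
\[
h=\dm,\qquad\nu_1=2D_1v^k/|D_1v^k|^2.
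\]
After Lemma \ref{lem:corr}, only the transfer with $k=3$ changes $D_3v$. For that transfer and $i=1,2$, the exponential factor and the subtracted term in Lemma \ref{lem:transfer}(c) do not depend on $M_0$. We can therefore choose $M_0$, vanishing near $\{t=T\}$, so that at the end of this step
\begin{equation}\label{eq:huge}
\max\{|D_3v^1|,|D_3v^2|\}\ge4M\quad\text{on }F.
\end{equation}
The block $D_3v$ will not change again.

\smallskip
{\it Step 2: players $1$ and $2$.} Let $\zeta=|D_3v^2|/M$, $\chi_1=\min\{1,(\zeta-2)_+\}$ and $\chi_2=\min\{1,(\zeta-1)_+\}$. Cap $c_1$ and $c_2$ at
\[
\kappa_1=\delta+(1-\chi_1)\eps_0/4,\qquad\kappa_2=\delta+\chi_2\,\eps_0/4.
\]
Then make three transfers:
\[
\begin{array}{llll}
\text{(i)}&k=1,&h=\dm+(1-\chi_1)S,&\nu_2=2D_2v^1/|D_2v^1|^2;\\[3pt]
\text{(ii)}&k=2,&h=\dm,&\nu_1=2(1-\chi_2)D_1v^2/|D_1v^2|^2,\quad\nu_3=2\chi_2D_3v^2/|D_3v^2|^2;\\[3pt]
\text{(iii)}&k=1,&h=2\dm,&\nu_3=2D_3v^1/\max\{|D_3v^1|,M\}^2.
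\end{array}
\]
Outside $F$ the caps do nothing and, by Lemma \ref{lem:transfer}(d), neither do the transfers. This proves the assertion near $\{t=T\}$.

\smallskip
{\it Step 3: admissibility of the transfers, slack and defects.} Transfer (i) does nothing on $\{\zeta\le2\}$, and in (ii) the block $\nu_1$ vanishes outside this set. So each $\nu_1$ and $\nu_2$ above is computed from a derivative that still has its initial value. Hence $|\nu_1|,|\nu_2|\le K$ and $|\nu_3|\le C/M$.

By \eqref{eq:R}, Lemma \ref{lem:burn} and Lemma \ref{lem:transfer}(a),(b), we find inductively that $|I|\le K\sqrt{\cm}$ throughout and that $\alpha$ changes by at most $K$. This determines the functions $S$. They do not depend on $\vartheta$.

Put $t_i=\min\{c_i^0,\kappa_i\}$, so that $\dm\le t_i\le\eps_0/2$. By \eqref{eq:R},
\begin{equation}\label{eq:t}
t_i\le R\dm\ \text{ if }\kappa_i=\delta\text{ or }y\notin F,\qquad\qquad t_i\ge\cm/K\ \text{ if }\kappa_i\ge\eps_0/4.
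\end{equation}
In a transfer, player $k$ loses at most a fraction $C\vartheta$ of the slack $c_k$. A punisher $i\in\{1,2\}$ loses at most $\vartheta K\cm$, and only at points where $c_i\ge\cm/K$. Indeed:
\begin{itemize}
\item in Step 1 the slack of player 1 has not been capped;
\item transfer (i) acts only where $\zeta>2$, and there $\kappa_2\ge\eps_0/4$;
\item in (ii) player 1 punishes only where $\zeta<2$, and there $\kappa_1\ge\eps_0/4$.
\end{itemize}
When player 3 punishes, $I_3$ and $c_3$ change by at most $K/M$. We choose $\vartheta$ small and $M$ large so that $t_i/2<c_i<2t_i$ at all times after $c_i$ has been capped.

On $\{\zeta\ge3\}$, transfer (i) leaves $|I_1|\le\dm+C\vartheta R\dm<2\dm$ for small $\vartheta$, and (ii) does not change $I_1$ there. So, before (iii), the set $\{|I_1|\ge2\dm\}$ lies in $F\cap\{\zeta<3\}$. There $|D_3v^1|\ge4M$ by \eqref{eq:huge}. Thus in every transfer $\nu\cdot Dv^k=2$ on $\{|I_k|\ge h\}$, as Lemma \ref{lem:transfer} requires.

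At the end we have $0<c_i<\eps_0$ and $|I_i|\le2\dm+C\vartheta c_i+K/M<10c_i<c_i^{2/3}$. These are the first two conditions in \eqref{eq:good}. From now on $\vartheta$ is fixed.

\smallskip
{\it Step 4: the exposures.} We claim that at the end $\rho_i\ge1/K$ for all $i$, provided $M$ is large. Outside $F$ this holds because $D_1v$ and $D_2v$ are unchanged.

Let $y\in F$. Put $l=2$ if $\zeta(y)\ge2$, and $l=1$ otherwise. Then $\rho_l\ge|D_3v^l|\ge M$. At $y$, the block $D_lv$ is changed by at most one transfer, namely (ii) if $l=2$ and (iii) if $l=1$. In that transfer $c_l\ge\cm/K$ by \eqref{eq:t}, and $\nu_3$ is the only non-zero block of $\nu$. Lemma \ref{lem:transfer}(c) gives, for the final state,
\[
|D_lv^i|\ge\frac1K-\frac KM\big(1+{\bf 1}_{i\ne3}|D_3v^i|\big),\qquad i\ne l.
\]
If $i\ne3$ and $|D_3v^i|\ge1$, then $\rho_i\ge1$. Otherwise the right-hand side is at least $1/(2K)$ for large $M$. This proves the claim.

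It remains to check the third condition in \eqref{eq:good}. Recall that $c_i\ge\dm/2$ for all $i$. If $t_k\le R\dm$, then
\[
\frac{c_k^{5/6}}{\rho_kc_i^{2/3}}\le K\dm^{1/6}\le K\delta^{1/6}<\eps_0
\]
by the choice of $\delta$. If $t_k>R\dm$, then $y\in F$ and $\kappa_k>\delta$ by \eqref{eq:t}. So either $k=1$ and $\zeta<3$, or $k=2$ and $\zeta>1$. In both cases $\rho_k\ge M$, and the condition holds strictly by the choice of $M$.
\end{proof}

\section{Global solutions of the Nash system and the convergence problem}\label{sec:5}

\subsection{The main theorem}
We first adjust a subsolution near the final time.

\begin{lem}\label{lem:layer}
Let $(w,\bar\alpha)$ be a non-degenerate subsolution and $\eps>0$. There are a subsolution $(w^0,\alpha^0)$ and a function $R$ as in Proposition \ref{prop:big}, with $|w^{0,i}-w^i|\le(T+1)\eps$ and $|\alpha^0-\bar\alpha|\le\eps(T-t)^{-1/2}$. If $(w,\bar\alpha)$ is uniform, then $R$ and $\alpha^0-\bar\alpha$ can be taken bounded.
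\end{lem}
\begin{proof}
Write $s=T-t$. Scalars are added to every component. Replacing $w$ by $w+\eps s$, we may assume that $c_i\ge\eps$. In this proof $c,I,\rho$ refer to $(w,\bar\alpha)$. Let $\alpha^G_i=-\pa_pH^i(x,D_iG^i)$ and $f^i=\alpha^G\cdot DG^i+L^i(\alpha_i^G)\in C^1(\R^n)$. The pair
\[
w^\flat=G+sf+s^{3/2},\qquad\alpha_i^\flat=-\pa_pH^i(x,D_iw^{\flat,i})
\]
has zero defect. Its slack is $\frac32\sqrt s+O(s)$, locally uniformly in $x$.

At $t=T$ we have $|\alpha^G-\bar\alpha|\le\Lambda|I|$. Hence, for $a$ on the segment from $\bar\alpha$ to $\alpha^G$,
\begin{equation}\label{eq:E}
|\pa_tw^i+a\cdot DG^i+L^i(a_i)|\le C\Gamma_0(x),\qquad\Gamma_0:=\big(1+|c|+|I|^2+|I||\rho|\big)(T,\cdot).
\end{equation}
In particular $(w^\flat-w)/s$ tends, as $s\to0$, to $\varphi:=f+\pa_tw(T,\cdot)$, and $|\varphi|\le C\Gamma_0$.

Fix smooth functions $\chi,\Theta$ on $[0,\infty)$. The function $\chi$ takes values in $[0,1]$, equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$. The function $\Theta$ vanishes on $[0,1]$, is constant on $[4,\infty)$, and satisfies $0\le\Theta'\le1$, with $\Theta'=1$ on $[2,3]$. Take a smooth $\Gamma\ge C_1\Gamma_0$, with $C_1=C_1(N,d,\Lambda)$ large. In the uniform case take $\Gamma$ constant. For smooth $\omega:\R^n\to(0,\infty)$ put $z=s/\omega^2$ and
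\[
w^0=w+\chi(z)(w^\flat-w)+\Gamma\omega^2\Theta(z),\qquad\alpha^0=\bar\alpha+\chi(z)(\alpha^\flat-\bar\alpha).
\]

Using a partition of unity, we can make $\omega+|D\omega|$ smaller than any given positive continuous function of $x$. Write $o(1)$ for quantities that then become small in the same sense, uniformly in $t$. The term $\Gamma\omega^2\Theta(z)$ has spatial gradient $o(1)\omega$ and time derivative $-\Gamma\Theta'(z)$. The term $\chi(z)(w^\flat-w)$ has spatial gradient $o(1)$ and time derivative $-(\chi+z\chi')\varphi+o(1)$. Thus $w^0-w$ and $Dw^0-Dw$ are $o(1)$, and $|I^0|\le C|I|+o(1)$. There are three regions:
\begin{itemize}
\item For $z\le2$ we have $c_i^0=(\frac32+o(1))\sqrt s+\Gamma\Theta'(z)$ and $|I^0|=o(1)\sqrt s$. Moreover $I^0=0$ for $z\le1$.
\item For $2\le z\le3$, \eqref{eq:E} gives $|c_i^0-\Gamma|\le C\Gamma_0\le\Gamma/2$.
\item For $z\ge3$ we have $c_i^0=c_i+\Gamma\Theta'(z)+o(1)\ge\eps/2$.
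\end{itemize}
So \eqref{eq:R} holds with a constant $R$ on each set $[0,T)\times\{|x|\le r\}$, and on all of $\Omega$ in the uniform case. Finally, $\alpha^0-\bar\alpha$ is bounded by $C|I|+o(1)$ and vanishes for $s\ge3\omega^2$. This gives the bounds on $\alpha^0-\bar\alpha$.
\end{proof}

\begin{thm}\label{thm:main}
Let $N\ge3$, $d\ge1$ and $T>0$, and let Assumption \ref{as} hold.
\begin{enumerate}
\item Let $(w,\bar\alpha)$ be a non-degenerate subsolution and $\eps>0$. There is a classical solution $v$ of \eqref{eq:nash}, with feedback $\alpha$, such that $\sup_Q|v-w|\le\eps$ and every solution of $\dot X=\alpha(t,X)$ on an interval $[t_0,t_1]\subset[0,T]$ satisfies
\begin{equation}\label{eq:track}
\Big|X_{t_1}-X_{t_0}-\int_{t_0}^{t_1}\bar\alpha(t,X_t)\dd t\Big|\le\eps.
\end{equation}
If $(w,\bar\alpha)$ is uniform, then $\alpha-\bar\alpha$ is bounded.
\item Let $w\in C^1(Q;\R^N)$ be non-degenerate, with $w(T,\cdot)=G$. If \eqref{eq:feas} holds, then $w$ is a uniform limit of classical solutions. Conversely, if $w$ is a locally uniform limit of classical solutions, then \eqref{eq:feas} holds.
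\end{enumerate}
\end{thm}
\begin{proof}
(1) Take $(w^0,\alpha^0)$ from Lemma \ref{lem:layer} and $u(t,x)=x$, so that $g=\alpha^0$. Apply Proposition \ref{prop:big} and then Proposition \ref{prop:iter}, both with $\err=\eps(T-t)$. We get a state $(v,\alpha,u)$ on $\Omega$ with $c=0$ and $I=0$, and
\[
|v-w^0|,\ |u-x|,\ |g-\alpha^0|\le2\err.
\]

Near $\{t=T\}$, Proposition \ref{prop:big} changes $\alpha,c,Dv$ by at most $\err$, and the slack of $(w^0,\alpha^0)$ tends to zero as $t\to T$. By \eqref{eq:close}, both $\alpha-\alpha^0$ and $Dv-Dw^0$ tend to zero as $t\to T$, locally uniformly in $x$. By \eqref{eq:cI}, so does $\pa_tv-\pa_tw^0$. Hence $v$ extends to a classical solution on $Q$.

Along a solution of $\dot X=\alpha(t,X)$ we have $\frac{\rm d}{{\rm d}t}u(t,X_t)=g(t,X_t)$, and $|g-\bar\alpha|\le2\err+\eps(T-t)^{-1/2}$. Integrating and renaming $\eps$ gives \eqref{eq:track}. In the uniform case $R$ is bounded, so $\alpha-\alpha^0$ and $\alpha-\bar\alpha$ are bounded.

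(2) Assume \eqref{eq:feas}. Near each point a constant $a$ satisfies these inequalities with $\eps$ in place of $0$. They are convex in $a$, so a partition of unity gives a continuous $\bar\alpha$ for which $(w+\eps(T-t),\bar\alpha)$ is a subsolution. Now apply (1).

Conversely, let classical solutions $v_m$ converge to $w$ locally uniformly. Fix $y_0\in(0,T)\times\R^n$, and let $E_i(a)$ be the left-hand side of \eqref{eq:feas} at $y_0$. Each $E_i$ is convex and $\sum_iE_i$ is coercive. Hence $E(\R^n)+[0,\infty)^N$ is closed and convex. Suppose that it does not contain $0$. Then $\inf_a\lambda\cdot E(a)>0$ for some $\lambda\in[0,\infty)^N$. Adding a small multiple of $(1,\dots,1)$, we may assume that all $\lambda_i>0$.

The functions $\lambda\cdot(v_m-w)+|y-y_0|^2$ have local minimum points $y_m\to y_0$. At these points the derivatives of $\lambda\cdot v_m$ converge to those of $\lambda\cdot w$ at $y_0$. The function
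\[
(x,q,P)\mapsto\min_a\Big\{q+a\cdot P+\sum_i\lambda_iL^i(x,a_i)\Big\}=q-\sum_i\lambda_iH^i(x,P_i/\lambda_i)
\]
is continuous, and it is non-positive at $(q,P)=(\pa_t,D)(\lambda\cdot v_m)$. Therefore $\inf_a\lambda\cdot E(a)\le0$, a contradiction. The cases $t=0$ and $t=T$ follow by continuity and coercivity.
\end{proof}

\begin{cor}\label{cor:exist}
Suppose that $D_jG^i\ne0$ in $\R^n$ for $j\le3$ and $i\ne j$, and that $L^i(x,0)\le k(x_i)$ for some $k\in C^1(\R^d)$. Then \eqref{eq:nash} has infinitely many classical solutions for every $T>0$.
\end{cor}
\begin{proof}
For each $A\ge0$, the functions $w^i=G^i+(T-t)(k(x_i)+A)$ and $\bar\alpha=0$ form a non-degenerate subsolution.
\end{proof}

\subsection{The mean field limit}
Let $\mu_x=\frac1N\sum_j\delta_{x_j}$, $H^i(x,p)=H(x_i,\mu_x,p)$ and $G^i(x)=G(x_i,\mu_x)$, and suppose that Assumption \ref{as} holds for all $N$. The deterministic master equation is
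\begin{equation}\label{eq:master}
-\pa_tV+H(z,\mu,\pa_zV)-\int_{\R^d}\pa_\mu V(t,z,\mu,\tilde z)\cdot a^V(t,\tilde z,\mu)\dd\mu(\tilde z)=0,\qquad V(T,\cdot,\cdot)=G,
\end{equation}
where $a^V=-\pa_pH(z,\mu,\pa_zV)$. Let $V$ be a solution whose first derivatives are continuous for $t\in[0,T]$ and for which $a^V$ is Lipschitz in $(z,\mu)$, uniformly in $t$. The main theorem of \cite{BMM} provides such a $V$ for every $T$ when $H$ and $G$ are displacement monotone and satisfy the regularity assumptions of that paper.

\begin{cor}\label{cor:mfg}
Suppose that $\pa_\mu V(t,x_i,\mu_x,x_j)\ne0$ for all $N$, all $(t,x)\in Q$ and all $i\ne j$.
\begin{enumerate}
\item For every $N\ge3$ and $\eps>0$ there is a classical solution with $|v^i(t,x)-V(t,x_i,\mu_x)|\le\eps$ in $Q$. Its equilibrium trajectories from $(t_0,x)$ stay within $\eps$ of the mean field equilibrium trajectories started from $\mu_x$ at time $t_0$.
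\item Let $b:[0,T]\times\R^d\to\R^d$ be bounded and Lipschitz, with flow $\Phi_t$, and let $r>0$. There is $A\ge0$ such that, for every $N\ge3$ and $\eps>0$, some classical solution satisfies $|v^i-V(t,x_i,\mu_x)-A(T-t)|\le\eps$ in $Q$, and all its equilibrium trajectories from $(0,x)$ with $\max_i|x_i|\le r$ satisfy
\[
\max_i\sup_{t\le T}|X^i_t-\Phi_t(x_i)|\le\eps.
\]
\end{enumerate}
In particular, for every compactly supported probability measure $\mu_0$, the flow $(\Phi_t)_\sharp\mu_0$ is a limit of empirical measures of Markov perfect equilibria of the $N$-player games.
\end{cor}
\begin{proof}
Let $w^i=V(t,x_i,\mu_x)$ and $\alpha^V_i=a^V(t,x_i,\mu_x)$. Then $D_jw^i={\bf 1}_{i=j}\pa_zV+\frac1N\pa_\mu V(t,x_i,\mu_x,x_j)$, so $w$ is non-degenerate. Equation \eqref{eq:master} at $(t,x_i,\mu_x)$ says exactly that $(w,\alpha^V)$ has zero slack. Since $\alpha^V$ is Lipschitz in $x$, part (1) follows from Theorem \ref{thm:main}(1) and Gr\"onwall's lemma. These also show that equilibrium trajectories exist up to time $T$.

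For (2), let $r'=r+T\sup|b|$. Take a Lipschitz cutoff $\chi:\R^n\to[0,1]$ that equals $1$ where $\max_i|x_i|\le r'$ and $0$ where $\max_i|x_i|\ge r'+1$. Put $\bar\alpha_i=\alpha^V_i+\chi\,(b(t,x_i)-\alpha_i^V)$. On the support of $\chi$, the triples $(x_i,\mu_x,x_j)$ lie in a compact set that does not depend on $N$. Hence
\[
(\bar\alpha-\alpha^V)\cdot Dw^i+L^i(\bar\alpha_i)-L^i(\alpha^V_i)\le A
\]
with $A$ independent of $N$, and $(w+A(T-t),\bar\alpha)$ is a non-degenerate subsolution. The field $\bar\alpha$ is Lipschitz in $x$, and its trajectories from the given initial points are $(\Phi_t(x_i))_i$. We conclude as before.
\end{proof}

\begin{ex}
The hypothesis on $V$ holds for every $T$ if $d=1$, $H=p^2/2$, and $G$ satisfies the assumptions of \cite{BMM} together with $\pa_\mu G>0$ and $\pa_{z\mu}G\le0$. One such function is $G=\frac{z^2}2+\kappa(2-\tanh z)\int\tanh\dd\mu$, with $\kappa>0$ small.

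Indeed, the final positions $Z$ of the mean field equilibrium solve $Z_j+(T-t)\pa_zG(Z_j,\mu_Z)=x_j$. The Jacobian $\mathcal J$ of the left-hand side is positive definite by displacement monotonicity, and its off-diagonal entries are non-positive. So $\mathcal J^{-1}$ has non-negative entries. Differentiating $w^i=\frac{|Z_i-x_i|^2}{2(T-t)}+G(Z_i,\mu_Z)$ gives, for $j\ne i$,
\[
D_jw^i=\frac1N\sum_l\pa_\mu G(Z_i,\mu_Z,Z_l)\,(\mathcal J^{-1})_{lj}>0.
\]
\end{ex}

\begin{ex}\label{ex:social}
Let $d=1$, $H=p^2/2$ and $G=\int\tilde z\dd\mu(\tilde z)$. Then $V=G$, and nobody moves in the mean field equilibrium. The social optimum is $\bar\alpha_i=-1$, with costs $w^i=G^i-(T-t)/2$. This pair is a uniform subsolution. So for every $N\ge3$ the social optimum is approached by Markov perfect equilibria with bounded continuous feedbacks.
\end{ex}

\subsection{An obstruction to higher regularity}

\begin{prop}\label{prop:reg}
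Let $d=1$ and $H=p^2/2$. There is a displacement monotone $G$ that satisfies the assumptions of \cite{BMM} and of Corollary \ref{cor:exist}, and such that for no $N\ge2$ and no $\gamma\in(\frac12,1]$ does \eqref{eq:nash} have a $C^{1,\gamma}$ solution in a neighborhood of $(T,0)$ in $Q$.
\end{prop}
\begin{proof}
Let $W(z)=\sum_{k\ge1}k^{-2}4^{-k}\cos(2^kz)$, so that $W''$ is bounded and uniformly continuous. Let $\psi\in C_c^\infty(\R)$ equal $1$ near $0$, and set
\[
G(z,\mu)=\frac{z^2}2+\int\big[\tanh\tilde z+\kappa\,\psi(z)\psi(\tilde z)W(z-\tilde z)\big]\dd\mu(\tilde z).
\]
This function is bounded below and has bounded, uniformly continuous second derivatives. For small $\kappa>0$ it is displacement monotone and $\pa_\mu G>0$.

Suppose that $v$ is a $C^{1,\gamma}$ solution near $(T,0)$, and write $s=T-t$. We have $D_jG^i(0)=1/N$ for all $i,j$. Expanding the quadratic terms of \eqref{eq:nash} around this value gives
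\[
\mathcal Lv:=\pa_sv+\mathcal A(D)v=\text{const}+O\big((s+|x|)^{2\gamma}\big),\qquad N\mathcal A(\xi)_{ij}={\bf 1}_{i=j}\sum_l\xi_l+{\bf 1}_{i\ne j}\,\xi_j.
\]
Let $\chi(s,x)$ be a smooth cutoff with small support, equal to $1$ near the origin. Then $\mathcal L(\chi v)$ satisfies the same estimate on all of $[0,\infty)\times\R^N$.

At $\xi^0=(1,-1,0,\dots,0)$, the matrix $\mathcal A$ has the simple eigenvalue $\mathrm i/N$, with left eigenvector $(1,\mathrm i,0,\dots,0)$. These continue smoothly to an eigenvalue $\tau(\xi)$ and a left eigenvector $\ell(\xi)$ near $\xi^0$. Take a smooth $\phi$ with $\phi(\xi^0)=1$, supported in a ball around $\xi^0$ of radius less than $1/4$ on which $\operatorname{Im}\tau>0$. Set
\[
\mathcal K_\lambda(s,x)=\lambda^N\int\phi(\xi)\ell(\xi)e^{\mathrm i\lambda(\tau(\xi)s-\xi\cdot x)}\dd\xi.
\]
The kernel $\mathcal K_1$ decays rapidly on $[0,\infty)\times\R^N$, and all its moments in $x$ vanish. Each $\mathcal K_\lambda$ is annihilated by the transpose of $\mathcal L$. Integration by parts gives
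\[
\int\mathcal K_\lambda(0,x)\cdot(\chi v)(0,x)\dd x=-\iint\mathcal K_\lambda\cdot\mathcal L(\chi v)\dd x\dd s=O(\lambda^{-1-2\gamma}).
\]

Near $x=0$, the function $G^i$ is the sum of a smooth function and $\frac\kappa N\sum_jW(x_i-x_j)$. The smooth part contributes $O(\lambda^{-3})$ to the left-hand side, and so does removing $\chi$ from the other part. For $\lambda=2^k$, the only frequency of that part in $\lambda\operatorname{supp}\phi$ is $\lambda\xi^0$. It appears in $G^1$ and in $G^2$. Hence the left-hand side equals
\[
(2\pi)^N\frac{(1+\mathrm i)\kappa}{2N}\,k^{-2}\lambda^{-2}+O(\lambda^{-3}).
\]
This is not $O(\lambda^{-1-2\gamma})$ when $\gamma>1/2$.
\end{proof}

\begin{rmk}\label{rmk:scope}
Some condition on the externalities is needed. If $H^i$ and $G^i$ depend on $x$ only through $x_i$, Lemma \ref{lem:verif} shows that any solution whose feedback has linear growth consists of the single-agent value functions. Condition \eqref{eq:nd} is nevertheless a real restriction: it fails, for instance, when a cost has a local extremum in the position of one of the three chosen players.

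The solutions we construct are not claimed to be symmetric under permutations of the players. Their feedbacks are only continuous, and we control their growth only for uniform subsolutions. We do not treat $N=2$ in Theorem \ref{thm:main}. With common noise, the second order term would restrict the waves to directions with $\sum_j\xi_j=0$, and the proof of Lemma \ref{lem:step} does not cover this case.
\end{rmk}

\end{document}
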